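\documentclass[12pt]{article}
\usepackage[letterpaper,top=2cm,bottom=2cm,left=3cm,right=3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,allcolors=blue]{hyperref}

\newcommand{\rr}{\mathbb{R}}
\newcommand{\cc}{\mathbb{C}}
\newcommand{\zz}{\mathbb{Z}}
\newcommand{\fM}{\mathfrak{M}}
\DeclareMathOperator{\ind}{ind}
\DeclareMathOperator{\nul}{nul}
\DeclareMathOperator{\Fix}{Fix}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\begin{document}
\title{Relative Periodic Orbits with Prescribed Energy and Angular Momentum in the Three-Body Problem}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the planar three-body problem with arbitrary positive masses, and with binary collisions regularized, has infinitely many relative periodic orbits for every negative energy and every nonzero angular momentum. They exist on each connected component of the reduced energy surface, including at critical levels. The surface is five-dimensional and non-compact, and the reduced action is multivalued. We show that long excursions of one body create, in a single degree, arbitrarily many homology classes with different lifetimes in the action filtration. An estimate of the Morse index and the Gromoll--Meyer argument show that finitely many periodic orbits cannot account for these classes.
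\end{abstract}

\noindent{\bf AMS Subject Classification:} 70F07, 37J46, 70H12, 58E05

\medskip
\noindent{\bf Key Words:} three-body problem, relative periodic orbits, regularization, Morse index, multivalued action

\tableofcontents

\section{Introduction and main results}

Three point masses $m_1,m_2,m_3>0$ move in the plane $\cc$ under Newtonian attraction, with center of mass fixed at the origin. In the normalized Jacobi coordinates
\[
x=\sqrt{\tfrac{m_1m_2}{m_1+m_2}}\,(q_2-q_1),\qquad
y=\sqrt{\tfrac{m_3(m_1+m_2)}{m_1+m_2+m_3}}\,\Bigl(q_3-\tfrac{m_1q_1+m_2q_2}{m_1+m_2}\Bigr),
\]
the configuration $q=(x,y)\in\cc^2$ satisfies $\ddot q=\nabla U(q)$, where $U=\sum_{i<j}m_im_j/|q_i-q_j|$. The energy and the angular momentum are
\[
h=\tfrac12|\dot q|^2-U(q),\qquad \varpi=x\wedge\dot x+y\wedge\dot y,
\]
with $x\wedge\dot x=\operatorname{Im}(\bar x\dot x)$. We fix $h$ and $\varpi$, divide by rotations, and regularize binary collisions in the sense of Levi-Civita. This gives the five-dimensional \emph{energy surface} $\fM(h,\varpi)$. For $\varpi\ne0$ there are no triple collisions, by Sundman's theorem. Periodic orbits on $\fM(h,\varpi)$ are the \emph{relative periodic orbits} of the three-body problem. An orbit is \emph{symmetric} if it is invariant under the time reversal induced by $(q,\dot q)\mapsto(\bar q,-\dot{\bar q})$.

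Does every negative energy surface carry infinitely many periodic orbits? Several symmetric subproblems with two degrees of freedom are now understood. Hu, Ou, Qiao and Yang \cite{HOQY} answered the question on compact regular energy surfaces for a class of anisotropic Kepler problems, which includes the hip-hop $(1+2n)$-body problem and the $n$-pyramidal problem with $n\le472$. Hu, Liu, Ou, Qiao and Salom\~ao \cite{HLOQS} treated the spatial isosceles three-body problem. On compact surfaces both papers use the results of Cristofaro-Gardiner, Hryniewicz, Hutchings and Liu \cite{CHHL} on Reeb flows with two periodic orbits. On unbounded surfaces, \cite{HLOQS} uses the twist near parabolic infinity, a mechanism familiar from the Sitnikov problem \cite{Moser}. These tools apply to three-dimensional flows.

For the full three-body problem, the results known to us on a prescribed surface $\fM(h,\varpi)$ need a small parameter. Poincar\'e's continuation method \cite{Poincare} applies near limiting problems, for example when two masses are small. Moeckel \cite{Moeckel} and Moeckel and Montgomery \cite{MM15} found infinitely many periodic orbits for small nonzero angular momentum and open sets of masses. Guardia, Mart\'in, Paradela and Seara \cite{GMPS} constructed horseshoes for large angular momentum, provided the masses are not all equal. Variational methods \cite{BR,CM,Chen} need no small parameter, but they prescribe data such as the period, a symmetry or a rotation angle, and not the pair $(h,\varpi)$.

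We answer the question for all masses and all $\varpi\neq0$.

\begin{thm}\label{thm:main}
Let $m_1,m_2,m_3>0$, $h<0$ and $\varpi\neq0$. Then every connected component of $\fM(h,\varpi)$ contains infinitely many geometrically distinct symmetric periodic orbits.
\end{thm}

The level $(h,\varpi)$ need not be regular. The condition on the energy is sharp.

\begin{cor}\label{cor:main}
Fix three positive masses and a nonzero angular momentum. The planar or spatial three-body problem, with binary collisions regularized, has infinitely many relative periodic orbits of energy $h$ if $h<0$, and none if $h\ge0$.
\end{cor}

\begin{rem}
An orbit in Theorem \ref{thm:main} may have finitely many binary collisions in each period. We do not prove that infinitely many of the orbits are collision-free, and we do not treat $\varpi=0$. The proof is by contradiction and does not locate the orbits.
\end{rem}

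The idea of the proof is as follows. Consider paths on which two bodies form a binary and make $n$ half revolutions, while the third makes $j$ one-way trips between the binary and a distance of order $n^{2/3}$. For fixed $j$, the minimax level of the action over such paths is
\[
C_1n+C_2\,j^{2/3}n^{1/3}+o(n^{1/3}).
\]
We show that a homology class of the sublevel sets is born near the $j$-th level and dies near the next one. The levels themselves say little, because the reduced action is defined only modulo $\pi\varpi$. The \emph{lifetime} of a class, however, does not depend on the branch of the action, and different $j$ give different lifetimes. By adjusting $n$ we obtain arbitrarily many lifetimes in one degree. Finitely many periodic orbits can produce only a bounded number.

Several ingredients are borrowed. The regularization is Lema\^itre's \cite{Lemaitre,MM13}. Bahri and Rabinowitz \cite{BR} used the Morse theory of a binary with a distant third body, at fixed period. Multivalued actions go back to Novikov \cite{Novikov}. Their barcodes were developed by Usher and Zhang \cite{UZ}, and Shelukhin \cite{Shelukhin} used bar lengths to find infinitely many periodic points. Bounding the period by the index is a known device for magnetic flows \cite{BT,GG,ABM}. Iterates are handled as by Gromoll and Meyer \cite{GM2}.

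Section \ref{sec:pre} sets up a smooth action functional for the regularized problem. In Section \ref{sec:index} we estimate the Morse index and derive a criterion for infinitely many periodic orbits. In Section \ref{sec:action} we verify the criterion and prove Theorem \ref{thm:main} and Corollary \ref{cor:main}. Appendix \ref{sec:app} states the facts from Morse theory that we use. All homology has coefficients in $\zz/2$.

\section{Preliminaries}\label{sec:pre}

\subsection{Reduction and regularization}

By scaling we take $h=-1/2$, and we write $\fM=\fM(-1/2,\varpi)$. Put $r=|q|$ and $R=|y|$. Nonzero configurations modulo rotation form $\rr_+\times\cc P^1$, with metric $dr^2+r^2g$, where $g$ is the Fubini--Study metric. The function $\hat U=rU$ on $\cc P^1$ has poles at the three binary collisions $B_1,B_2,B_3\in\rr P^1$, where $B_1=\{x=0\}$. On a narrow cone $|x|\le\delta R$,
\begin{equation}\label{eq:U}
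U=\frac a{|x|}+U_1,\qquad U_1=\frac bR\Bigl(1+O\bigl(|x|/R\bigr)\Bigr),
\end{equation}
where $a,b>0$ and $U_1$ is smooth and homogeneous of degree $-1$.

By Routh reduction, the collision-free arcs of orbits on $\fM$ are the free-time extremals of
\begin{equation}\label{eq:routh}
\int\Bigl(\frac12\bigl(\dot r^2+r^2|\tfrac{d}{dt}[q]|_g^2\bigr)+U-\frac{\varpi^2}{2r^2}-\frac12\Bigr)dt-\varpi\theta .
\end{equation}
Here $\theta$ is the angle through which a lift with zero angular momentum turns, relative to a local section. On the cone we use the section $q=(x,R)$. Then
\begin{equation}\label{eq:theta}
\theta=-\int\frac{x\wedge dx}{r^2},
\end{equation}
and \eqref{eq:routh} becomes $\int L\,dt$ with
\begin{equation}\label{eq:L}
L=\frac12|\dot x|^2+\frac a{|x|}+\frac12\dot R^2+U_1-\frac{(\varpi-x\wedge\dot x)^2}{2r^2}-\frac12 .
\end{equation}

Take the real projective coordinate on $\cc P^1$ in which $B_1,B_2,B_3$ are $0,1,\infty$. Number $B_2,B_3$ so that this coordinate increases with $x/y$ at $B_1$. Lema\^itre's map is
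\[
\Pi:\Sigma=\cc\cup\{\infty\}\to\cc P^1,\qquad \Pi(u)=\Bigl(\frac{2u}{1+u^2}\Bigr)^2 .
\]
It is the quotient map of the group $u\mapsto\pm u^{\pm1}$, with simple branch points at the six preimages of the $B_i$. Define
\[
\kappa_0(u)=\bar u,\qquad \kappa_1(u)=-\bar u,\qquad \iota(u)=-u .
\]
The fixed circles $\Gamma_0,\Gamma_1$ of $\kappa_0,\kappa_1$ cover the arcs $[0,1]$ and $[-\infty,0]$ of collinear shapes. These arcs meet only at $B_1$.

Put $\omega=1/(\hat U\circ\Pi)$. In a local coordinate $w$ centered at a branch point, both $\omega$ and the conformal factor of $\Pi^*g$ are $|w|^2$ times a smooth positive function. So $\omega$ is smooth, and $\Pi^*g/\omega$ is a smooth Riemannian metric. We use this metric on $\Sigma$.

Near $u=0$, the ratio $x/y$ is the square of an odd holomorphic function of $u$ with real coefficients. Hence the part of $\Sigma\times\rr_+$ that lies over the cone and contains $u=0$ has coordinates $(z,R)$ with $x=z^2$. We call it $\mathcal C$. In these coordinates $\Gamma_0$ and $\Gamma_1$ are $z\in\rr$ and $z\in i\rr$, and $\iota$ is $z\mapsto-z$.

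\subsection{Topology of the energy surfaces}

The following description is classical; see \cite{Smale}.

\begin{lem}
The connected components of $\fM$ are the preimages of the connected components of $D=\{\hat U\ge|\varpi|\}\subset\cc P^1$. Each component of $D$ contains one of the points $B_i$.
\end{lem}

\begin{proof}
The energy relation says that $\hat U-\frac12(r+\varpi^2/r)$ is $r$ times the reduced kinetic energy. Thus $\fM$ projects onto $D$. Away from the $B_i$ the projection is proper, and its fibers are three-spheres or points. The $B_i$ are interior points of $D$, and collision states are limits of other states. The set $D$ is semialgebraic, so it has finitely many components. This gives the first claim.

Each term of $U$ is strictly subharmonic on $\rr^4$, and $\Delta U=r^{-3}(\Delta_{S^3}\hat U-\hat U)$. Therefore $\hat U$ has no finite local maximum, which gives the second claim.
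\end{proof}

Fix a component $\fM_0$, lying over $D_0\subset D$, and label the bodies so that $B_1\in D_0$. Choose a smooth function $\beta:\cc P^1\to[0,1]$, invariant under conjugation, with $\beta=1$ near $D_0$ and $\beta=0$ near $D\setminus D_0$. We also regard $\beta$ as a function on $\Sigma$. Its only purpose is to remove the other components. Take $\delta$ so small that $\beta=1$ on the cone, and that the three cones belonging to the three pairs are disjoint.

\subsection{The action functional}

In the regularized time the radial kinetic Hamiltonian degenerates at collisions. To keep the action smooth, we describe the radial velocity by a control.

A partition of unity of the form $\sum\chi_i^2=1$ gives a smooth vector-valued function $Z_0$ on $\Sigma$ with $|Z_0|^2=\omega$. Put $Z=\frac12(Z_0,Z_0\circ\iota,Z_0\circ\kappa_0,Z_0\circ\kappa_1)$. Then $|Z|^2=\omega$, and $Z$ is equivariant when $\iota,\kappa_0,\kappa_1$ act on its target by permuting the four blocks.

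Let $P$ be the set of quadruples $\gamma=(u,r,v,\ell)$, where $u\in H^1([0,1],\Sigma)$, $r\in H^1([0,1],\rr_+)$, $v$ is an $L^2$ function with values in the target of $Z$, and $\ell>0$, subject to
\[
u(0)\in\Gamma_0,\qquad u(1)\in\Gamma_1,\qquad (\log r)'=\langle Z(u),v\rangle .
\]
It is a Hilbert manifold with coordinates $(u,\log r(0),v,\ell)$, and we give it the product metric. Physical time is defined by $dt=\ell\,r\,\omega(u)\,ds$, so $\ell\,ds=U\,dt$ away from collisions. Set
\[
K=\frac1{2\ell}\int_0^1r\bigl(|u'|^2+|v|^2\bigr)ds,\qquad
T=\int dt,\qquad N=\int\frac{dt}r,\qquad Y=\int\frac{dt}{r^2}.
\]

A lift of $\Pi\circ u$ with zero angular momentum that starts in $\rr^2$ ends in $e^{i\Theta}\rr^2$. This defines a smooth function $\Theta:P\to\rr/\pi\zz$. Its differential is $\int\Omega(\delta u,u')\,ds$, where $\Omega$ is a constant multiple of the pullback of the area form of $g$. The involution $\iota$ acts freely on $\{T>0\}$. On the Hilbert manifold
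\[
X=\{(\gamma,\theta)\in P\times\rr:\ T>0,\ \theta\equiv\Theta(\gamma)\}/\iota
\]
we have the smooth function
\[
S=K+\ell\int_0^1\beta(u)\,ds-\frac T2-\frac{\varpi^2}2Y-\varpi\theta .
\]
The \emph{deck transformation} $\theta\mapsto\theta+\pi$ changes $S$ by $-\pi\varpi$.

We say that a point of $X$ \emph{lies in $\mathcal C$} if its path does and $\theta$ is given by \eqref{eq:theta}. If $t$ is constant on an interval of $s$, then so are $u$ and $r$. Hence $z$ and $R$ are functions of $t$, jointly continuous in $t/T$ and the path. The derivative of $(x,R)$ in $s$ vanishes almost everywhere on $\{dt/ds=0\}$, so $(x,R)$ is absolutely continuous in $t$. Since $(r')^2\le r^2\omega|v|^2$,
\begin{equation}\label{eq:SL}
S\ge\int_0^TL\,dt\qquad\text{for paths in }\mathcal C .
\end{equation}
Equality holds if $v$ is a multiple of $Z(u)$ and there are only finitely many collisions.

We need two auxiliary functions. Let $N_0>0$ be the constant of Lemma \ref{lem:short} below. Choose a smooth non-increasing function $\chi$ on $(0,\infty)$ with $0\le\chi(N)\le1/N$, with $\chi=0$ on $[N_0,\infty)$, and with $\chi(N)\to\infty$ as $N\to0$. Define
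\[
f=S-\chi(N),\qquad G=K+\ell+T+Y+\chi(N),\qquad f_\eta=f+\eta G .
\]

\begin{lem}\label{lem:PS}
For each $\Lambda$, the set $\{G\le\Lambda,\ |f|\le\Lambda\}$ is complete. A sequence in it along which convex combinations of $df$ and $dG$ tend to zero has a convergent subsequence. At a critical point of a convex combination of $f$ and $G$, the Hessian is the sum of a positive definite isomorphism and a compact operator.
\end{lem}

\begin{proof}
On this set $N$ is bounded below, and hence so is $\ell$. We have
\[
\int|(\log r)'|\,ds\le(2KY)^{1/2},\qquad \min r\le T/N,\qquad \max r\ge N/Y .
\]
So $r,\ell,T$ range in compact subsets of $\rr_+$, and $\|u'\|_{L^2}$, $\|v\|_{L^2}$ and $\theta$ are bounded. Completeness follows.

Pass to a subsequence along which $u_i,v_i$ converge weakly, $u_i,r_i$ converge uniformly, and $\ell_i,\theta_i$ converge. In a chart, test the differential on $(u_i-u,v_i-v)$. The induced variation of $r$ tends to zero uniformly. The coefficient of $K$ in every convex combination is $1$, and we obtain
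\[
\int r_i\bigl(\langle u_i',u_i'-u'\rangle+\langle v_i,v_i-v\rangle\bigr)ds\to0 .
\]
This gives strong convergence. Likewise, the Hessian is $\ell^{-1}\int r(|\delta u'|^2+|\delta v|^2)\,ds$ plus terms that contain a factor $\delta u$, $\delta r$ or $\delta\ell$. These terms are compact.
\end{proof}

We next identify the critical points of $f_\eta$ for $0\le\eta\le\eta_0$, where $\eta_0$ is small. At such a point put
\[
\beta_\eta=\frac{\beta+\eta}{1+\eta},\quad E=\frac{1/2-\eta}{1+\eta},\quad
\nu=\frac{\varpi^2-2\eta}{1+\eta},\quad \varpi_\eta=\frac\varpi{1+\eta},\quad
\mu=-\frac{1-\eta}{1+\eta}\chi'(N).
\]
Then $\mu\ge0$, and we may assume $1/3\le E\le1/2$ and $\nu\ge\varpi^2/2$. With $\mu$ held fixed, the point is critical for
\begin{equation}\label{eq:frozen}
K+\ell\int\beta_\eta\,ds+\mu N-ET-\frac\nu2Y-\varpi_\eta\theta .
\end{equation}
Let $p_r$ be the Lagrange multiplier of the constraint on $(\log r)'$. Varying $v$ gives $v=\ell p_rZ(u)/r$. The remaining equations are Hamilton's equations, in the time $\ell s$, for
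\begin{equation}\label{eq:H}
\mathcal H=\frac{|p_u|^2+\omega p_r^2}{2r}-\beta_\eta-\omega\Bigl(\mu-Er-\frac\nu{2r}\Bigr).
\end{equation}
Here $p_r$ is conjugate to $\log r$, and the symplectic form is twisted by $\varpi_\eta\Omega$. Varying $\ell$ gives $\mathcal H=0$. The natural boundary conditions say that the orbit runs from $\Fix_0$ to $\Fix_1$, where
\[
\Fix_i=\{u\in\Gamma_i,\ p_u|_{T\Gamma_i}=0,\ p_r=0\}.
\]
This is the fixed set of the time reversal $\hat\kappa_i$ induced by $\kappa_i$. Reflecting at both ends, we extend the critical point to a periodic orbit, along which the mutual distances have period $2T$ in physical time. Where $\beta=1$, collisions are isolated, since $|p_u|^2=2r$ at a collision.

For $\eta=\mu=0$ and $\beta=1$, \eqref{eq:H} is the regularized three-body Hamiltonian, and its zero level is a fourfold cover of $\fM$; see \cite{MM13}.

Finally, multiplying $r$ or $\ell$ by a constant in \eqref{eq:frozen} gives two identities for critical points. They are equivalent to
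\begin{equation}\label{eq:virial}
K+\frac\nu2Y=ET,\qquad \ell\int\beta_\eta\,ds+\mu N=2ET .
\end{equation}

\section{The index estimates}\label{sec:index}

\subsection{The index bounds the length}

\begin{lem}\label{lem:concave}
If $\delta$ is small, there are $r_1,C>0$ with the following property. Let $0\le\eta\le\eta_0$ and $\mu\ge0$, and consider an orbit on $\mathcal H=0$ in the region where $|x|\le\delta R$, $r\ge r_1$ and $\beta=1$. Then $R$ is a strictly concave $C^1$ function of $t$. If $\mu=0$, then $\ddot R\ge-C/R^2$ between collisions. The same holds in the Jacobi coordinates of the other two pairs.
\end{lem}

\begin{proof}
In the coordinates $(z,R)$, the velocity $\dot R$ is the momentum conjugate to $R$. So it is continuous at collisions. Between collisions the orbit is the reduction of a solution of $\ddot q=\nabla(U+\mu/r+\nu'/r^2)$, where $\nu'=(\varpi_\eta^2-\nu)/2$, with energy $-E$ and angular momentum $\varpi_\eta$. For this solution, in the inertial frame,
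\[
\ddot R=\frac{(\varpi_\eta-x\wedge\dot x)^2}{R^3}+\partial_R\Bigl(U_1+\frac\mu r+\frac{\nu'}{r^2}\Bigr).
\]
For large $r_1$ the energy relation gives
\[
(x\wedge\dot x)^2\le2|x|^2\Bigl(\frac a{|x|}-\frac E2+\frac\mu R\Bigr)\le\frac{a^2}E+2\delta^2\mu R .
\]
Hence $\ddot R\le CR^{-3}+4\delta^2\mu R^{-2}-\frac12(b+\mu)R^{-2}<0$ for small $\delta$ and large $r_1$. The lower bound follows from the same formula.
\end{proof}

\begin{lem}\label{lem:short}
There is $N_0>0$, independent of $\chi$, such that no critical point of $f_\eta$ with $0\le\eta\le\eta_0$ has $N\le N_0$.
\end{lem}

\begin{proof}
By \eqref{eq:virial}, $K\le T/2$. By the Cauchy--Schwarz inequality, both $\int|r'|\,ds$ and $\int r\sqrt\omega\,|u'|\,ds$ are at most $(2KT)^{1/2}\le T\le N\max r$. So if $N\le1/2$, then $\max r\le2\min r$, and $\Pi\circ u$ has length at most $2N$.

This curve joins two arcs that meet only at $B_1$. As $N\to0$ it therefore converges uniformly to $B_1$. In particular $\beta_\eta=1$ along it, and \eqref{eq:virial} gives $\ell\le T=\ell\int r\omega\,ds$. Since $\omega\to0$ uniformly, we get $\min r\to\infty$. For small $N$, Lemma \ref{lem:concave} then makes the periodic function $R$ strictly concave, which is impossible.
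\end{proof}

Thus $\chi(N)$ vanishes near every critical point of $f_\eta$, and $\mu=0$.

\begin{prop}\label{prop:index}
If $\eta_0$ is small, there is $C$ such that every critical point $\gamma$ of $f_\eta$, $0\le\eta\le\eta_0$, satisfies
\[
G(\gamma)\le C\,(1+\ind\gamma)^3 .
\]
Every critical point of $f$ extends to a symmetric periodic orbit on $\fM_0$.
\end{prop}

\begin{proof}
The equation $\mathcal H=0$ gives $\beta_\eta\ge\omega\sqrt{2E\nu}$. For $\eta=0$ this inequality defines $D_0\cup\{B_2,B_3\}$. For small $\eta$ it defines a subset of a small neighborhood of that set. A small disc around $B_2$ or $B_3$ does not meet both arcs $\Pi(\Gamma_i)$. Hence $\Pi\circ u$ stays near $D_0$, in the interior of $\{\beta=1\}$, and it stays in $D_0$ if $\eta=0$. This proves the last statement. By \eqref{eq:virial} we also have $G\le CT$, so it remains to bound $T$.

We first show that
\begin{equation}\label{eq:rmax}
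\max r\le C(1+T^{2/3}).
\end{equation}
Along the orbit $U\ge E$, so the smallest mutual distance is bounded. After enlarging $r_1$, every point of the orbit with $r\ge r_1$ lies in one of the three cones. By Lemma \ref{lem:concave}, the periodic orbit cannot stay in $\{r\ge r_1\}$. Suppose $\max r\ge4r_1$. On the excursion that contains the maximum, the corresponding $R$ has an interior maximum $R_*\ge\frac34\max r$. It then falls to $R_*/2$ within time $2T$. During this fall $\ddot R\ge-4C/R_*^2$, so $R_*^3\le16CT^2$. This proves \eqref{eq:rmax}.

Next we apply the Kepler scaling with a variable factor. Let $\lambda(t)>0$ be smooth. Keep the curve of shapes, replace $r$ by $\lambda^2r$, and replace $dt$ by $\lambda^3dt$. In $P$ this means
\[
\tilde\ell\,d\tilde s=\lambda\ell\,ds,\qquad
\tilde v\,d\tilde s=\bigl(v+2\ell r(\dot\lambda/\lambda)Z(u)\bigr)ds .
\]
Since $\gamma$ is smooth, a finite-dimensional space of functions $\lambda$ gives a smooth family in $X$. The angle $\theta$ does not change. Up to terms that are affine in $\lambda$, the functional \eqref{eq:frozen} becomes
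\[
\int_0^T\Bigl(\frac{2r^2\dot\lambda^2}\lambda-E\lambda^3-\frac\nu{2r^2\lambda}\Bigr)dt .
\]
Its second variation at $\lambda=1$ in the direction $\phi$ is
\[
\int_0^T\Bigl(4r^2\dot\phi^2-6E\phi^2-\frac\nu{r^2}\phi^2\Bigr)dt\le\int_0^T\bigl(4(\max r)^2\dot\phi^2-2\phi^2\bigr)dt .
\]
This is negative definite on the span of the functions $\sin(k\pi t/T)$ with $1\le k\le T/(5\max r)$. Hence $T\le5(1+\ind\gamma)\max r$. Together with \eqref{eq:rmax}, this gives $T\le C(1+\ind\gamma)^3$.
\end{proof}

\subsection{Iterated orbits}

We now draw consequences from the assumption that we want to refute:
\begin{itemize}
\item[(F)] $\fM_0$ contains only finitely many symmetric periodic orbits.
\end{itemize}
We write $C_m(\gamma)$ for the critical groups of $f$; see Appendix \ref{sec:app}.

\begin{prop}\label{prop:GM}
Assume {\rm(F)}. Then the critical points of $f$ are isolated, and there is $J_0$ such that
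\[
\sum_\gamma\dim C_m(\gamma)\le J_0\qquad\text{for every }m .
\]
The sum runs over critical points modulo deck transformations.
\end{prop}

\begin{proof}
Let $\zeta$ be the orbit of $\mathcal H$ that extends a critical point, with $\zeta(0)\in\Fix_0$. On $\Fix_0\cap\Fix_1$ we have $\mathcal H=-1$. So $\zeta$ avoids this set and is not constant. By reversibility, $\zeta$ is nowhere tangent to $\Fix_i$. The times at which it meets $\Fix_0\cup\Fix_1$ therefore form a discrete set.

The reversals $\hat\kappa_0,\hat\kappa_1$ commute. Hence this set of times, with its labels $0$ and $1$, is invariant under reflection in each of its points. It follows that the set is $\ell_0\zz$ for some $\ell_0>0$, and that the labels alternate. The critical points starting at $\zeta(0)$ are thus $\gamma_k=\zeta|_{[0,k\ell_0]}$ with $k$ odd. By (F) there are finitely many possible points $\zeta(0)$. So the critical points are isolated, and it suffices to treat one $\zeta$. We parametrize $\gamma_k$ by $[0,k]$, so that $\ell$ varies near $\ell_0$.

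\emph{Step 1: $\dim C_*(\gamma_k)$ is bounded, and $\nul\gamma_k\le7$.}
Let $\mathcal L_k$ be the space of $(u,r,v,\ell)$ defined for $s\in\rr$, satisfying the constraint on $(\log r)'$, and such that $\gamma(s+2k)=\iota\gamma(s)$. It is a Hilbert manifold near $\zeta$, because $Z(u)\not\equiv0$. The action over $[0,2k]$ is a smooth function there, defined up to a constant.

Consider the two transformations
\[
(\mathsf s\gamma)(s)=\iota\gamma(s+2),\qquad
\mathsf r(u,r,v)(s)=(\kappa_0u,\,r,\,-\kappa_0v)(-s).
\]
They generate a finite dihedral group that fixes $\zeta$ and preserves the action. The fixed set of $\mathsf r$ is the path space near $\gamma_k$. For $k'\mid k$, the common fixed set of $\mathsf r$ and $\mathsf s^{k'}$ is the path space near $\gamma_{k'}$. On each, the action is a positive multiple of $f$ plus a constant.

The kernel of the Hessian on $\mathcal L_k$ embeds equivariantly in the space of solutions of the linearized Hamilton equations, with a constant $\delta\ell$ allowed. This space has dimension $7$. Neither it nor the linear action of $\mathsf s$ on it depends on $k$. Choose $k_0$ so that every eigenvalue of $\mathsf s$ that is a root of unity is a $k_0$-th root of unity. On the kernel $\mathsf s^k=1$, so $\mathsf s$ is diagonalizable there. Hence $\mathsf s^{k'}=1$ on the kernel, where $k'=\gcd(k,k_0)$.

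Perform the Lyapunov--Schmidt reduction on $\mathcal L_k$ equivariantly. It commutes with restriction to fixed sets. So the reduced functions at $\gamma_k$ and $\gamma_{k'}$ agree up to a positive factor and a constant. By (A2) of the appendix, $\dim C_*(\gamma_k)=\dim C_*(\gamma_{k'})$. There are finitely many $k'$, which proves Step 1.

\emph{Step 2: the number of $k$ with $C_m(\gamma_k)\ne0$ is bounded independently of $m$.}
Let $i_k$ be the index of the Hessian at $\gamma_k$ on variations that fix $\ell$ and both end values of $(u,r)$. Then $i_k\le\ind\gamma_k\le i_k+5$. Such variations can be extended by zero to longer intervals. The Hessian, computed with the multiplier $p_r$, is the integral of a local expression. So variations supported on non-overlapping intervals are orthogonal for it.

By Proposition \ref{prop:index}, $i_{k_1}\ge1$ for some odd $k_1$. It follows that $i_k$ is non-decreasing and that $i_{k+k_1+1}\ge i_k+1$. If $C_m(\gamma_k)\neq0$, then $m-12\le i_k\le m$ by (A2). This holds for at most $13(k_1+1)$ values of $k$.
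\end{proof}

\subsection{A criterion for infinitely many periodic orbits}

Write $f^c=\{f<c\}$. We do not know whether $f$ satisfies the Palais--Smale condition. In any fixed degree, Proposition \ref{prop:index} replaces it.

\begin{prop}\label{prop:morse}
Assume {\rm(F)}. For all $m$ and all $c<d$,
\[
\dim H_m(f^d,f^c)\le\sum_{c\le f(\gamma)\le d}\dim C_m(\gamma).
\]
\end{prop}

\begin{proof}
Take finitely many relative cycles with independent classes in $H_m(f^d,f^c)$. They lie in $\{G<\Lambda\}$ for some $\Lambda$. By Proposition \ref{prop:index} we may also assume that every critical point of $f_\eta$ with $0\le\eta\le\eta_0$ and $G\ge\Lambda$ has index at least $m+2$.

Put $\delta_1=\eta_0/(d-c+1)$. By (A1), choose a regular value $\Lambda'>\Lambda+2/\delta_1$ of $G$. Again by (A1), choose $c'\in(c-1,c)$ such that $c'$ is a regular value of $f$, and such that no point of $\{f=c',\,G=\Lambda'\}$ is critical for any $f_\eta$ with $\eta\ge0$. We take $c'$ so close to $c$ that the boundaries of our cycles lie in $f^{c'}$, and that no critical point with $C_m\ne0$ has its value in $[c',c)$. The latter is possible by Proposition \ref{prop:GM}.

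By Lemma \ref{lem:PS} there is $\epsilon\in(0,1)$ such that all convex combinations of $df$ and $dG$ are bounded away from zero on
\begin{equation}\label{eq:corner}
\{G=\Lambda',\ c'\le f\le c'+\epsilon(d-c')\}.
\end{equation}
Choose a smooth $\psi:[0,\Lambda']\to[\epsilon,1]$, equal to $1$ on $[0,\Lambda]$ and to $\epsilon$ near $\Lambda'$, with $-\delta_1\le\psi'\le0$. On $\{G\le\Lambda'\}$ define
\[
F=c'+\frac{f-c'}{\psi(G)} .
\]
On $\{c'\le F\le d\}$ we have $c'\le f\le F$ and
\[
\psi\,dF=df+\eta\,dG,\qquad \eta=-(F-c')\psi'(G)\in[0,\eta_0].
\]
So this set is complete, and $F$ satisfies the Palais--Smale condition on it. It meets $\{G=\Lambda'\}$ in the set \eqref{eq:corner}. The value $c'$ is regular for $F$. At a critical point,
\[
\psi\,d^2F=d^2f_\eta-(F-c')\psi''(G)\,dG\otimes dG .
\]
Hence the critical points with $G\ge\Lambda$ have index at least $m+1$. The others are finitely many critical points of $f$, near which $F=f$.

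Choose a regular value $d'<d$ of $F$, close to $d$. Our cycles are then cycles of the pair $(\{F\le d'\},\{F\le c'\})$. This pair is contained in $(f^d,f^c)$, so they are independent in its homology. Now (A3) bounds their number as claimed.
\end{proof}

The next definition describes a class that is born in $[c^-,c^+]$ and dies in $[d^-,d^+]$.

\begin{defi}
A \emph{bar of degree $m$} consists of numbers $c^-<c^+<d^-<d^+$, with $d^--c^+\ge1$, and classes
\[
\alpha\in H_m(f^{d^+},f^{c^+}),\qquad \Phi\in H^{m-1}(f^{d^-},f^{c^-})
\]
such that $\langle\Phi,\partial\alpha\rangle=1$. Here $\partial\alpha\in H_{m-1}(f^{c^+},f^{c^-})$. The \emph{length interval} of the bar is $[d^--c^+,\,d^+-c^-]$.
\end{defi}

\begin{prop}\label{prop:criterion}
Suppose that for every $J$ there are $J$ bars of a common degree with pairwise disjoint length intervals. Then $\fM_0$ contains infinitely many symmetric periodic orbits.
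\end{prop}

\begin{proof}
Assume (F), and fix $m$. Let $\mathcal D$ be the set of values of $f$ at critical points with $C_m\neq0$. It is invariant under $\pi\varpi\zz$ and finite modulo this group. Choose $\epsilon_0\in(0,1)$ smaller than all gaps of $\mathcal D$. For $d\in\mathcal D$ and $l\ge1$, let $V(d,l)$ be the image of
\[
H_m(f^{d+\epsilon_0},f^{d-l})\longrightarrow H_m(f^{d+\epsilon_0},f^{d-\epsilon_0}).
\]
This space shrinks as $l$ grows. Because of the deck transformations, its dimension depends only on $d$ modulo $\pi\varpi$. By Propositions \ref{prop:GM} and \ref{prop:morse},
\[
\mathcal N(l)=\sum_{d\in\mathcal D/\pi\varpi\zz}\dim V(d,l)
\]
is a non-increasing function with values in $\{0,\dots,J_0\}$. We show that it drops across the length interval of every bar of degree $m$. This is a contradiction for $J>J_0$.

For $e\ge c^+$, the formula $\langle\Phi,\partial\,\cdot\,\rangle$ defines a linear form on $H_m(f^e,f^{c^+})$, compatible with inclusions. It vanishes for $e\le d^-$ and is nonzero for $e=d^+$. Let $d\in[d^-,d^+]$ be the infimum of the $e$ for which it is nonzero.

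Let $0<\epsilon\le\epsilon_0$, and choose $\alpha'\in H_m(f^{d+\epsilon},f^{c^+})$ on which the form is $1$. We claim that the image of $\alpha'$ in $H_m(f^{d+\epsilon},f^{d-\epsilon})$ does not come from a class $\alpha''\in H_m(f^{d+\epsilon},f^{c^-})$. Indeed, the form vanishes on the image of $\alpha''$. By exactness, $\alpha'-\alpha''$ would then come from a class in $H_m(f^{d-\epsilon},f^{c^+})$ on which the form is $1$. This contradicts the choice of $d$.

In particular $H_m(f^{d+\epsilon},f^{d-\epsilon})\neq0$ for all small $\epsilon$, so $d\in\mathcal D$. Taking $\epsilon=\epsilon_0$ shows that $V(d,d-c^+)\ne V(d,d-c^-)$. Therefore $\mathcal N(d^--c^+)>\mathcal N(d^+-c^-)$.
\end{proof}

\section{Estimates of the action}\label{sec:action}

For odd $n$ and $j\ge2$ put
\[
T_n=n\pi a,\qquad e_j=T_n+\tfrac32(j\pi b)^{2/3}T_n^{1/3},
\]
with $a,b$ as in \eqref{eq:U}.

\begin{prop}\label{prop:bars}
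Fix $j\ge2$ and a small $\varepsilon>0$. For all sufficiently large odd $n$, there is a bar of degree $n+j+1$ with
\[
c^\pm=e_j\pm\varepsilon n^{1/3},\qquad d^\pm=e_{j+1}\pm\varepsilon n^{1/3}.
\]
\end{prop}

We construct $\Phi$ in Section \ref{sec:lower} and $\alpha$ in Section \ref{sec:upper}, and we compute their pairing in Section \ref{sec:pairing}. Constants may depend on $j$. Error terms refer to $n\to\infty$ and are uniform over the paths considered. We write
\[
A=\int_0^T\Bigl(\frac12|\dot x|^2+\frac a{|x|}\Bigr)dt,\qquad
I=\int_0^T\Bigl(\frac12\dot R^2+\frac bR\Bigr)dt,\qquad \rho=n^{3/5}.
\]

\subsection{The lower estimate}\label{sec:lower}

Gordon \cite{Gordon} proved that a planar loop of period $2\tau$ that winds around the origin, or passes through it, has Kepler action at least $\frac32(2\pi a)^{2/3}(2\tau)^{1/3}$. Doubling a path by reflection gives
\begin{equation}\label{eq:gordon}
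\int_0^\tau\Bigl(\frac12|\dot x|^2+\frac a{|x|}\Bigr)dt\ge\frac32(\pi a)^{2/3}\tau^{1/3}
\end{equation}
for every $H^1$ path with one end in $[0,\infty)$ and the other in $(-\infty,0]$. Such a path has length at least $\max|x|$. So its action is also at least $\max|x|^2/(2\tau)$.

For a path in $\mathcal C$ define the moments
\[
M_l=\int_0^T(3\rho-R)_+\cos\frac{l\pi t}T\,dt,
\]
and let $\Psi=(\Psi_1,\Psi_2,\Psi_3)$, where
\begin{gather*}
\Psi_1=\bigl(\operatorname{Im}(i^{-k}z(kT/n))\bigr)_{k=1}^{n-1},\qquad \Psi_2=T-T_n,\\
\Psi_3=(\min R-2\rho,\ M_1,\dots,M_{j-1}).
\end{gather*}
Here $z$ is evaluated in physical time. The involution $\iota$ changes the sign of $\Psi_1$ and fixes $\Psi_2,\Psi_3$. So $\Psi$ is a continuous section of a real vector bundle of rank $n+j$. Let $\mathcal O\subset X$ be the open set of paths in $\mathcal C$ along which $|x|<n^{1/5}$ and $R>\rho$.

\begin{lem}\label{lem:lower}
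Let $\gamma$ be a zero of $\Psi$ in the closure of $\mathcal O$.
\begin{itemize}
\item[(i)] If $\max|x|=n^{1/5}$, then $f(\gamma)\ge T_n+C^{-1}n^{2/5}$.
\item[(ii)] $f(\gamma)\ge e_j-o(n^{1/3})$.
\item[(iii)] If also $M_j=0$, then $f(\gamma)\ge e_{j+1}-o(n^{1/3})$.
\end{itemize}
\end{lem}

\begin{proof}
Along $\gamma$ we have $U_1=(1+o(1))b/R$ and
\[
\frac{(\varpi-x\wedge\dot x)^2}{2r^2}\le\varpi^2n^{-6/5}+n^{-4/5}|\dot x|^2 .
\]
Also $\chi(N)\le\max r/T\le2(2\rho+\sqrt{2TI})/T=o(1)(1+I)$. By \eqref{eq:L} and \eqref{eq:SL},
\begin{equation}\label{eq:lower}
f\ge(1-2n^{-4/5})A-\tfrac12T_n+(1-o(1))I-o(1).
\end{equation}
Since $\Psi_1=0$ and $n$ is odd, $(-1)^kx(k\pi a)\in[0,\infty)$ for $k=0,\dots,n$. By \eqref{eq:gordon}, each of these $n$ time intervals contributes at least $\frac32\pi a$ to $A$. In case (i), one of them contributes at least $n^{2/5}/(2\pi a)$, and (i) follows. In general $A\ge\frac32T_n$, so
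\[
f\ge T_n+(1-o(1))I-O(n^{1/5}).
\]
For (ii) it remains to prove
\begin{equation}\label{eq:I}
I\ge\bigl(\tfrac32(j\pi b)^{2/3}-o(1)\bigr)T_n^{1/3}.
\end{equation}

Extend $W=(3\rho-R)_+$ to an even $2\pi$-periodic function of $\vartheta=\pi t/T$. It is nonnegative and not identically zero, and its Fourier coefficients of orders $\pm1,\dots,\pm(j-1)$ vanish. A classical quadrature argument shows that $W$ cannot vanish on a closed arc of length $2\pi/j$. Indeed, after a rotation the arc is $|\vartheta|\le\pi/j$. The trigonometric polynomial
\[
\frac{1+\cos j\vartheta}{\cos\vartheta-\cos(\pi/j)}
\]
has degree $j-1$ and vanishes at the $j$ equally spaced points $(2k+1)\pi/j$. So it has mean zero and is orthogonal to $W$. But it is negative almost everywhere outside the arc, a contradiction.

Now put $\hat R(\sigma)=T^{-2/3}R(T\sigma)$, extended evenly to $\rr/2\zz$. Then
\[
T^{-1/3}I=\int_0^1\Bigl(\frac12\hat R'^2+\frac b{\hat R}\Bigr)d\sigma .
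\]
Suppose \eqref{eq:I} fails along a sequence. A subsequence of the functions $\hat R$ converges weakly in $H^1$, and uniformly, to a function $\hat R_\infty$. Its action on $[0,1]$ is less than $\frac32(j\pi b)^{2/3}$. Since $\rho T^{-2/3}\to0$, the limit has a zero on every closed arc of length $2/j$.

Thus the components of $\{\hat R_\infty>0\}$ have lengths $\tau_i\le2/j$. Their sum is $2$, because the action is finite. Apply \eqref{eq:gordon}, with $b$ in place of $a$, to both halves of each component. The action on $\rr/2\zz$ is then at least
\[
3(\pi b)^{2/3}\sum(\tau_i/2)^{1/3}\ge3(j\pi b)^{2/3}\sum\tau_i/2=3(j\pi b)^{2/3}.
\]
This contradiction proves (ii). Statement (iii) is (ii) with $j+1$ in place of $j$.
\end{proof}

Let $\mathcal V=\mathcal O\cap\{M_j>0\}\cap f^{d^-}$, and let $\mathcal Z$ be the zero set of $\Psi$ in $\mathcal V$. For large $n$, parts (i) and (iii) show that $\mathcal Z$ is closed in $f^{d^-}$. Part (ii) shows that it is disjoint from $f^{c^-}$. Pull back the mod $2$ Thom class by $\Psi$, and apply excision and restriction:
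\[
H^{n+j}(\mathcal V,\mathcal V\setminus\mathcal Z)\cong H^{n+j}(f^{d^-},f^{d^-}\setminus\mathcal Z)\longrightarrow H^{n+j}(f^{d^-},f^{c^-}).
\]
The resulting class is $\Phi$. Its value on a relative cycle is the mod $2$ intersection number of the cycle with $\mathcal Z$.

\subsection{The upper estimate}\label{sec:upper}

Throughout, $T\in[T_n/2,2T_n]$. We define the motions of the binary and of the third body separately.

\emph{The binary.} Let $\mathbb S\cong S^{n-1}$ be the set of functions
\[
\xi(\tau)=\sum_{k\text{ odd},\ -n<k\le n}\xi_ke^{ik\pi\tau/2},\qquad \xi_k\in\rr,\quad\sum\xi_k^2=1,
\]
on $[0,1]$. Then $\xi(0)\in\rr$, $\xi(1)\in i\rr$ and $\int_0^1|\xi|^2=1$. Put $\lambda_1=a(T/T_n)^{2/3}$, and let
\[
z=\lambda_1^{1/2}\xi(\tau),\quad x=z^2\qquad\text{at time}\qquad t=T\int_0^\tau|\xi|^2 .
\]
With $\Delta=\sum(n-|k|)\xi_k^2$, direct computation gives
\begin{equation}\label{eq:A}
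A=\frac{aT}{\lambda_1}+\frac{\pi^2\lambda_1^2}{2T}\sum k^2\xi_k^2\le\frac32T_n^{2/3}T^{1/3}-C^{-1}\Delta .
\end{equation}
The Cauchy--Schwarz inequality with weights $1+n-|k|$ gives
\begin{equation}\label{eq:xmax}
\max|x|\le\lambda_1\Bigl(\sum|\xi_k|\Bigr)^2\le C(1+\Delta)\log n .
\end{equation}

\emph{The third body.} Let $Q(\sigma)=1+\sum_{l=1}^{j+1}Q_l\cos l\pi\sigma$ be positive. If $Q$ has degree at most $k$, then
\begin{equation}\label{eq:FR}
\int_0^1\frac{Q'^2}Q\,d\sigma\le k^2\pi^2 .
\end{equation}
Indeed, by the Fej\'er--Riesz theorem $Q=|w|^2$, where $w$ is a combination of the functions $e^{i(l-k/2)\pi\sigma}$ with $0\le l\le k$. Then $Q'^2/Q\le4|w'|^2$, and Parseval's identity on $[-1,1]$ gives \eqref{eq:FR}.

Define $\lambda_2>0$ by
\[
\lambda_2^3=\frac{bT^2}{\max\{j^2\pi^2,\ \int_0^1Q'^2/Q\}} .
\]
It is continuous in $(T,Q)$ and comparable to $n^{2/3}$. Let
\[
R=\lambda_2Q(\sigma)\qquad\text{at time}\qquad t=T\int_0^\sigma Q .
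\]
If $Q$ has degree at most $k$, where $k\in\{j,j+1\}$, then
\begin{equation}\label{eq:Iup}
I=\frac{bT}{\lambda_2}+\frac{\lambda_2^2}{2T}\int_0^1\frac{Q'^2}Q\,d\sigma\le\frac32(k\pi b)^{2/3}T^{1/3}.
\end{equation}
Since $Q'^2\le2Q\max|Q''|$ and $|Q_l|\le2$, we also have
\begin{equation}\label{eq:density}
(\dot R^2+1/R)\,dt\le Cn^{1/3}d\sigma .
\end{equation}

\emph{Keeping the path in the cone.} Choose a smooth concave function $\varphi:[0,\infty)\to[0,\delta)$ with $\varphi(w)=w$ for $w\le\delta/2$, constant for $w\ge\delta$. Let $\tilde z$ be the positive multiple of $z$ for which $\tilde x=\tilde z^2$ satisfies $|\tilde x|=R\,\varphi(|x|/R)$. With $w=|x|/R$,
\[
d|\tilde x|=\varphi'\,d|x|+(\varphi-w\varphi')\,dR,\qquad 0\le\varphi-w\varphi'\le\delta(1-\varphi').
\]
So $\tilde x=x$ where $|x|\le\delta R/2$. Elsewhere, convexity of the square and $|\tilde x|\le|x|$ give
\begin{equation}\label{eq:cap}
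|\dot{\tilde x}|^2\le|\dot x|^2+\dot R^2,\qquad \frac a{|\tilde x|}\le\frac{2a}{\delta R}.
\end{equation}

The path $(\tilde z,R)$ defines a point of $X$ in $\mathcal C$. Namely, we parametrize it by $\ell\,ds=U\,dt$ and take $v=(\log r)'Z(u)/\omega(u)$. This point depends continuously on $(\xi,T,Q)$. To see this, note that $\omega$ and $dt/d\tau$ are $|\xi|^2$ times smooth positive functions, and that $dr/d\tau$ is $|\xi|^2$ times a smooth function. Hence $ds/d\tau$ is smooth and positive, and $v$ is smooth, jointly in $\tau$ and $(\xi,T,Q,\lambda_2)$. Equality holds in \eqref{eq:SL}. The functions $\xi$ and $-\xi$ give the same point of $X$.

\begin{lem}\label{lem:upper}
If $Q$ has degree at most $k$, where $k\in\{j,j+1\}$, then at this point
\begin{equation}\label{eq:upper}
f\le\frac32\bigl(T_n^{2/3}+(k\pi b)^{2/3}\bigr)T^{1/3}-\frac T2+o(n^{1/3}).
\end{equation}
For fixed $n$, we have $f\to-\infty$ uniformly as $\min Q\to0$.
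\end{lem}

\begin{proof}
By \eqref{eq:U}, \eqref{eq:L}, \eqref{eq:density} and \eqref{eq:cap},
\begin{equation}\label{eq:up2}
f\le A+I-\frac T2+Cn^{1/3}\int_0^1\min\Bigl\{1,\frac{\max|x|}{\lambda_2Q}\Bigr\}d\sigma
-\int_0^T\frac{(\varpi-\tilde x\wedge\dot{\tilde x})^2}{2r^2}dt .
\end{equation}
If $\Delta\ge n^{1/2}$, the term $-C^{-1}\Delta$ in \eqref{eq:A} absorbs the term with the first integral. If $\Delta<n^{1/2}$, then $\max|x|/\lambda_2\to0$ by \eqref{eq:xmax}. By Dini's theorem, $\int_0^1\min\{1,\epsilon/Q\}\,d\sigma\to0$ as $\epsilon\to0$, uniformly on the compact set of nonnegative $Q$ of the given form. So this term is $o(n^{1/3})$. Now \eqref{eq:upper} follows from \eqref{eq:A} and \eqref{eq:Iup}.

Fix $n$, and let $C_n$ denote constants depending on $n$. We have $x\wedge\dot x=2\lambda_1^2(\xi\wedge\xi')/T$, so $|x\wedge\dot x|\le C_n|x|^{1/2}$. Therefore
\[
|\tilde x\wedge\dot{\tilde x}|=\frac{|\tilde x|^2}{|x|^2}\,|x\wedge\dot x|\le C_n|\tilde x|^{1/2}\le C_nR^{1/2}.
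\]
This is at most $|\varpi|/2$ where $Q$ is below some $\epsilon_n>0$. Since $\varpi\ne0$, the last integral in \eqref{eq:up2} is at least $C_n^{-1}\int_{\{Q\le\epsilon_n\}}d\sigma/Q$. As $Q'$ is bounded, this tends to infinity uniformly when $\min Q\to0$.
\end{proof}

Choose $\delta_n>0$ so small that $f<0$ whenever $\min Q=\delta_n$, and that $\lambda_2\delta_n<\rho$ always holds. Let
\[
\mathcal Q=\{Q:\ Q_{j+1}\ge0,\ \min Q\ge\delta_n\},\qquad
\mathcal W=(\mathbb S/\pm)\times[T_n/2,2T_n]\times\mathcal Q .
\]
The set $\mathcal Q$ is a convex body in $\rr^{j+1}$. So $\mathcal W$ is a compact topological manifold with boundary, of dimension $n+j+1$, and we have a continuous map $\mathcal W\to X$.

The maximum over $T>0$ of the explicit part of \eqref{eq:upper} is
\[
\bigl(T_n^{2/3}+(k\pi b)^{2/3}\bigr)^{3/2}=e_k+o(1).
\]
At $T=T_n/2$ and $T=2T_n$, the right side of \eqref{eq:upper} is below $0.95\,T_n$ for large $n$. Hence, for large $n$:
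\begin{itemize}
\item $f<d^+$ on $\mathcal W$;
\item $f<c^+$ on the face $\mathcal W_0=\{Q_{j+1}=0\}$;
\item $f<c^-$ on all other faces.
\end{itemize}
The fundamental class of $\mathcal W$ therefore defines $\alpha\in H_{n+j+1}(f^{d^+},f^{c^+})$, and $\partial\alpha$ is represented by $\mathcal W_0$.

\subsection{The intersection number}\label{sec:pairing}

\begin{proof}[Proof of Proposition \ref{prop:bars}]
It remains to show that $\langle\Phi,\partial\alpha\rangle=1$. All paths of $\mathcal W_0$ lie in $\mathcal C$, so $\Psi$ is defined on all of $\mathcal W_0$.

Every zero of $\Psi$ on $\mathcal W_0$ lies in $\mathcal O$. Indeed, at a zero $T=T_n$, so $A\le\frac32T_n$ by \eqref{eq:A}. The conditions $\Psi_1=0$ hold for $z$ as well as for $\tilde z$. By \eqref{eq:gordon}, each of the $n$ time intervals then contributes exactly $\frac32\pi a$ to $A$. Hence $|\tilde x|\le|x|\le C$. Also $\min R=2\rho>\rho$. So $\langle\Phi,\partial\alpha\rangle$ is the mod $2$ count of the zeros of $\Psi$ on $\mathcal W_0\cap\{M_j>0\}$.

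Up to positive factors, the components of $\Psi_1$ depend only on $\xi$. They define an odd map $S^{n-1}\to\rr^{n-1}$, whose count of zeros on $\mathbb S/\pm$ is $1$ by the Borsuk--Ulam theorem. The equation $\Psi_2=0$ has one simple solution. The map $\Psi_3$ does not depend on $\xi$, so we are left with its count of zeros at $T=T_n$.

There $\lambda_2$ is constant, by \eqref{eq:FR}. Put $\epsilon=\rho/\lambda_2$, which tends to $0$ with $n$. The condition $\min R=2\rho$ defines the sphere
\[
\mathcal S=\{(Q_1,\dots,Q_j):\ \min Q=2\epsilon\},
\]
which bounds a convex neighborhood of $0\in\rr^j$. We must count the points of $\mathcal S$ that $(M_1,\dots,M_j)$ maps to the positive last axis. It suffices to show that this map does not vanish on $\mathcal S$ and has degree $\pm1$.

For $0\le\lambda\le1$ put
\[
M_l^\lambda(Q)=\int_0^1(3\epsilon-Q)_+\,Q\,\cos\bigl(l\pi t_\lambda(\sigma)\bigr)d\sigma,\qquad
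t_\lambda(\sigma)=(1-\lambda)\int_0^\sigma Q+\lambda\sigma .
\]
Then $M_l^0=M_l/(\lambda_2T)$. We claim that $M^\lambda=(M_1^\lambda,\dots,M_j^\lambda)$ does not vanish on $\mathcal S$ when $\epsilon$ is small.

Otherwise, take zeros along a sequence $\epsilon\to0$, and pass to limits of $Q$, of $\lambda$, and of the normalized measures $(3\epsilon-Q)_+Q\,d\sigma$ on $\rr/2\zz$. The limit measure is even and is supported on the zeros of the limit polynomial. There are at most $j$ such zeros, since the polynomial is nonnegative, nonzero and of degree at most $j$. The limit of $t_\lambda$ is an odd homeomorphism of $\rr/2\zz$. Pushing forward, we obtain a probability measure with at most $j$ atoms whose Fourier coefficients of orders $1,\dots,j$ vanish. The Vandermonde determinant shows that this is impossible.

Finally, for $3\epsilon<1$,
\[
\sum_{l=1}^jQ_lM_l^1(Q)=\int_0^1(3\epsilon-Q)_+\,Q\,(Q-1)\,d\sigma<0 .
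\]
So $M^1$ is homotopic in $\rr^j\setminus\{0\}$ to minus the inclusion of $\mathcal S$. Its degree is $\pm1$, and so is that of $M^0$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:main}}

Fix $J$, and let $m$ be a large even number. For $j=2,4,\dots,2J$, apply Proposition \ref{prop:bars} with the odd number $n=m-j-1$. All the resulting bars have degree $m$. As $m\to\infty$,
\[
\frac{e_{j+1}-e_j}{m^{1/3}}\longrightarrow\frac{3\pi}2\,a^{1/3}b^{2/3}\bigl((j+1)^{2/3}-j^{2/3}\bigr).
\]
These $J$ limits are positive and distinct. The length interval of the bar with index $j$ has center $e_{j+1}-e_j$ and radius $2\varepsilon n^{1/3}$. For small $\varepsilon$ and large $m$, the intervals are therefore disjoint. By Proposition \ref{prop:criterion}, $\fM_0$ contains infinitely many symmetric periodic orbits. The component $\fM_0$ was arbitrary, so the theorem follows. \qed

\subsection{Proof of Corollary \ref{cor:main}}

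For $h<0$, apply Theorem \ref{thm:main}. In space, use the plane orthogonal to the angular momentum. For $h\ge0$, the Lagrange--Jacobi identity gives $\frac{d^2}{dt^2}r^2=4h+2U>0$ between collisions, and $r\dot r$ is continuous at binary collisions. So $r^2$ is strictly convex and cannot be periodic. \qed

\appendix
\section{Morse theory on Hilbert manifolds}\label{sec:app}

A general reference is \cite{Chang}. Let $F$ be a $C^\infty$ function on a separable Hilbert manifold. Call a critical point $\gamma$ \emph{admissible} if its Hessian is the sum of a positive definite isomorphism and a compact operator. Its index $\ind\gamma$ and nullity $\nul\gamma$ are then finite. The Lyapunov--Schmidt reduction gives a smooth \emph{reduced function} on a neighborhood of $0$ in the kernel of the Hessian. Its critical points and values correspond to those of $F$ near $\gamma$.

\begin{itemize}
\item[(A1)] The values of $F$ at admissible critical points form a null set. This is Sard's theorem, applied to countably many reduced functions.

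\item[(A2)] (Gromoll--Meyer \cite{GM1}.) Let $\gamma$ be an isolated admissible critical point with value $c$, and put $C_m(\gamma)=H_m(\{F<c\}\cup\{\gamma\},\{F<c\})$. Then $C_m(\gamma)$ is isomorphic to the critical group of the reduced function in degree $m-\ind\gamma$. It is finite-dimensional, and it vanishes unless $\ind\gamma\le m\le\ind\gamma+\nul\gamma$.

\item[(A3)] Let $c<d$ be regular values. Suppose that $F^{-1}[c,d]$ is complete, that $F$ satisfies the Palais--Smale condition on it, and that its critical points are admissible. Suppose that all of them have index greater than $m$, except for finitely many isolated points $\gamma_i$. Then
\[
\dim H_m(\{F\le d\},\{F\le c\})\le\sum_i\dim C_m(\gamma_i).
\]
To see this, use the perturbation theorem of Marino and Prodi \cite{MP} to replace the other critical points by finitely many nondegenerate ones, still of index greater than $m$. Then apply the Morse inequalities.

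The statement also holds on a domain $\{G\le\Lambda\}$, provided that on $F^{-1}[c,d]\cap\{G=\Lambda\}$ the differentials $dF,dG$ are bounded and their convex combinations are bounded away from zero. In that case a descending pseudo-gradient field can be chosen to point inward along the boundary, and the proof is unchanged.
\end{itemize}

\end{document}
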